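\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}

\title{Sierksma's conjecture is equivalent to its topological version}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Sierksma's conjecture on the number of Tverberg partitions is equivalent to its topological version:

Fix $r\ge3$. If for every $d$ every affine map $\Delta^{(d+1)(r-1)}\to\R^d$ has at least $((r-1)!)^d$ Tverberg partitions into $r$ parts, then the same is true for every continuous map. For prime $r$, both statements are equivalent to an explicit lower bound on the support of certain functions $\F_r^n\to\F_r$.
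\end{abstract}

\maketitle

\section{Introduction}

Let $N=(d+1)(r-1)$. A \emph{Tverberg partition} of a map $\phi:\Delta^N\to\R^d$ is an unordered partition of the vertices into $r$ nonempty parts such that the images of the $r$ faces they span have a common point. Every affine map has one \cite{tverberg}. Sierksma \cite{sierksma}, see also \cite[Conjecture~4.1]{barany-kalai}, conjectured that \emph{every affine map has at least $((r-1)!)^d$ Tverberg partitions.}

Many configurations attain this number \cite{white,bln}. The conjecture is easy for $r=2$ and for $d=1$, and it is known for $r=3$, $d=2$ \cite{hell2008,soberon}. When $r$ is a prime power, Vu\'ci\'c and \v Zivaljevi\'c \cite{vz} and Hell \cite{hell2007} proved lower bounds which for large $r$ are roughly the square root of the conjectured one. Their proofs use only an equivariant test map, so they apply to all continuous $\phi$.

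For the existence of partitions, affine maps are much better than continuous ones. If $r$ is not a prime power, a continuous map may have no Tverberg partition \cite{ozaydin,mw,frick}. For affine maps, Avvakumov and Karasev \cite{ak} extended Tverberg's theorem to all polytopes and all $r$, and M.~Blagojevi\'c and P.~Blagojevi\'c \cite{bb} showed for all $r\ge3$ that the number of partitions is exponential in $d$. One could therefore hope that convexity is the missing ingredient in a proof of Sierksma's conjecture. We show that it gives no advantage.

Let $\Sigma$ be the symmetric group on $r$ elements, $W=\R^r/\R(1,\dots,1)$, and $K_d$ the $r$-fold deleted product of $\Delta^N$. The top cells of $K_d$ correspond to ordered partitions of the vertices. A \emph{test map} is a continuous $\Sigma$-equivariant map $K_d\to W^d$. Its \emph{Tverberg partitions} are the unordered partitions whose closed cells contain a zero.

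\begin{theorem}
\label{theorem:main}
For every $r\ge3$ the following statements are equivalent.
\begin{itemize}
\item[(a)] For all $d\ge1$, every affine map $\Delta^N\to\R^d$ has at least $((r-1)!)^d$ Tverberg partitions.
\item[(b)] The same holds for every continuous map $\Delta^N\to\R^d$.
\item[(c)] The same holds for every test map $K_d\to W^d$.
\end{itemize}
If they fail, then there is $\epsilon>0$ such that for all large $d$ some affine map has at most $((r-1)!-\epsilon)^d$ Tverberg partitions.
\end{theorem}

For primes we can remove the topology as well.

\begin{theorem}
\label{theorem:prime}
Let $r$ be an odd prime. For $n=(r-1)D$, let $\mathcal P_n$ be the space of polynomials over $\F_r$ in $n$ variables of degree at most $r-2$ in each variable. Let $V\in\mathcal P_n$ be the product of the Vandermonde determinants of $D$ consecutive blocks of $r-1$ variables. Then {\rm(a)--(c)} are equivalent to the following statement.
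\begin{itemize}
\item[(d)] For all $D\ge1$, a function $f:\F_r^n\to\F_r$ such that
\[
\sum_c f(c)\bigl(P(c_1+1,\dots,c_n+1)-P(c)\bigr)=0\ \text{ for all }P\in\mathcal P_n,\qquad \sum_c f(c)V(c)\ne0,
\]
is nonzero at no fewer than $((r-1)!)^D$ points.
\end{itemize}
\end{theorem}

For $r=3$, the space $\mathcal P_n$ consists of the multilinear polynomials, $V=\pm\prod_i(c_{2i-1}-c_{2i})$, and the bound is $2^D$.

\begin{remark}
If $r$ is not a prime power, there are test maps without zeros \cite{ozaydin}, \cite[Theorem~2.2]{aks}, so (a)--(c) are all false. Our main concern is the case of prime powers, where the test map must vanish. We do not decide whether (a)--(c) hold for any prime power $r\ge3$. Also, the equivalence is between statements about all dimensions at once: our affine example lives in a much higher dimension than the test map it comes from.
\end{remark}

\begin{remark}
For an $N$-dimensional polytope $P$, Gr\"unbaum \cite[Theorem~11.1.1]{grunbaum} gave a homeomorphism $P\to\Delta^N$ under which faces pull back to subcomplexes. As pointed out in \cite{ak}, it is not affine, so it does not reduce the affine Tverberg theorem for $P$ to the one for the simplex. For the counting problem such a reduction is now valid: (a) implies that every continuous $\phi:P\to\R^d$ has at least $((r-1)!)^d$ unordered $r$-tuples of pairwise disjoint faces whose images meet. Indeed, transport $\phi$ to $\Delta^N$ and slightly perturb its test map so that all zeros lie in open top cells. The minimal faces of $P$ containing the $r$ points of a zero form such a tuple, and this tuple determines the partition. Now apply (c).
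\end{remark}

The main step of the proof simulates a test map by a point configuration. We find a block of $4(r-1)$ points and four dimensions which multiplies the number of partitions by exactly $((r-1)!)^4$, the factor that Sierksma's bound allows. The equations of the block are linear, but the average of its solutions is a \emph{nonlinear} function of its input (Lemma~\ref{lemma:unit}). Many parallel copies compute this function correctly for all but an exponentially small fraction of the partitions (Lemma~\ref{lemma:layer}), and such functions generate all equivariant maps (Lemma~\ref{lemma:network}). Averaging unreliable components is an idea of von Neumann \cite{vonneumann}, and the last step is in the spirit of approximation theorems for neural networks \cite{cybenko}. A separate algebraic argument removes the multiplicities of zeros (Lemma~\ref{lemma:simple}).

\section{Standard preparations}

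We fix $r\ge3$, put $k=r-1$, and call the elements of $[r]$ \emph{colors}. Let $u_1,\dots,u_r\in W$ be the images of the basis vectors. Every $b\in W$ can be written uniquely as $\sum_j b_ju_j$ with $\min_j b_j=0$. We call the $b_j$ the \emph{masses} of $b$ and use the norm $|b|=\max_j b_j$.

We use Sarkaria's linear form of the problem \cite{sarkaria}. A \emph{system} is a list of equations
\[
\sum_{a=1}^n v_{ga}X_a=0,\qquad g=1,\dots,D,
\]
with real coefficients $v_{ga}$. The unknowns have the form $X_a=x_au_{c(a)}\in W$, with \emph{mass} $x_a\ge0$ and \emph{color} $c(a)$. The equations say that $\sum_{c(a)=j}x_av_a$ does not depend on $j$, where $v_a\in\R^D$ is the $a$th column. A coloring $c$ is \emph{feasible} if it has a nonzero solution.

Suppose that $n=kD+1$ and that some linear combination of the equations has all coefficients positive. After positive rescaling, the columns lie in an affine hyperplane and define an affine map $\Delta^{kD}\to\R^{D-1}$. The feasible colorings are exactly its Tverberg partitions, each in $r!$ orderings. Every affine map arises in this way.

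For $n=k(d+1)+1$ we identify $K=K_d$ with the set of tuples $X=(X_1,\dots,X_n)$ in which every color has total mass $1$. It has dimension $kd$, the group $\Sigma$ acts on it freely, and $X_1,\dots,X_n$ span $W$ at each of its points. Call a test map \emph{simple} if it has finitely many zeros, each lying in an open top cell and having local degree $\pm1$.

\begin{theorem}[Linearization]
\label{theorem:linear}
Suppose a simple test map $K_d\to W^d$ has $z$ orbits of zeros. Then for every $\epsilon>0$ there are $d'$ and an affine map $\Delta^{k(d'+1)}\to\R^{d'}$ with at most $(z+\epsilon)\,k!^{\,d'-d}$ Tverberg partitions.
\end{theorem}

\begin{lemma}
\label{lemma:simple}
If {\rm(c)} fails, then for some $d$ there is a simple test map $K_d\to W^d$ with fewer than $k!^{\,d}$ orbits of zeros.
\end{lemma}

\begin{proof}[Deduction of Theorem~\ref{theorem:main} from Theorem~\ref{theorem:linear} and Lemma~\ref{lemma:simple}]
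A continuous $\phi$ has the same Tverberg partitions as the test map $(p_1,\dots,p_r)\mapsto\sum_j\phi(p_j)\otimes u_j$. So (c)$\Rightarrow$(b)$\Rightarrow$(a). If (c) fails, then (a) fails by Lemma~\ref{lemma:simple} and Theorem~\ref{theorem:linear}.

Now let an affine map to $\R^d$ have $w<k!^{\,d}$ partitions. A small perturbation creates no new ones, so by general position we may assume that all masses are positive in every nonzero solution of its system. Take $t$ copies of this system which share the last unknown $X_n$ and no other. Add $j\le d$ equations of the form $Z_1+\dots+Z_k+X_n=0$, each with $k$ new unknowns. The result defines an affine map in dimension $d'=t(d+1)+j-1$.

In a nonzero solution $X_n\ne0$. Given the color of $X_n$, each copy has $k!\,w$ feasible colorings and each added equation has $k!$. Hence there are at most $(w/k!^{\,d})^t\,k!^{\,d'}$ Tverberg partitions. Every large $d'$ has this form, which proves the last assertion.
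\end{proof}

\section{Proof of Theorem~\ref{theorem:linear} modulo lemmas}

Given $0<y_1<y_2<y_3$, a \emph{hat} is a nonzero continuous function $h(s,t)$ on the quadrant $s,t\ge0$ which vanishes for $t\le y_1s$ and for $t\ge y_3s$, and is linear on each of the two sectors between the rays $t=y_is$. It is determined by the $y_i$ up to a factor. For a function $h$ on the quadrant and $b,b'\in W$ put
\[
\Psi_h(b,b')=\sum_{i\ne j}h(b_i,b'_j)(u_i+u_j).
\]
For a hat $h$ this is an equivariant, piecewise linear, Lipschitz map $W^2\to W$.

\begin{lemma}[The unit]
\label{lemma:unit}
For every hat $h$ there is a list of four equations in $4k$ unknowns, with right-hand sides $b,b',0,0$, where $B=(b,b')\in W^2$ is called the \emph{input}. There are also a real linear combination of the unknowns, called the \emph{output}, and a finite set $\mathcal L$ of nonzero linear functionals on $W^2$, with the following properties.
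\begin{itemize}
\item[$(I)$] Some linear combination of the left-hand sides has all coefficients positive.
\item[$(II)$] All masses in a solution are at most $C(|b|+|b'|)$, where $C$ depends only on $r$ and $h$.
\item[$(III)$] Let $B$ be \emph{regular}, that is, $\Lambda(B)\ne0$ for all $\Lambda\in\mathcal L$. Then exactly $k!^4$ colorings have a solution, and each has only one. The average of the $k!^4$ outputs is $\Psi_h(B)$. As long as the signs of the $\Lambda(B)$ do not change, these colorings stay the same and their solutions depend linearly on $B$.
\end{itemize}
\end{lemma}

We will run many copies of the unit on slightly different inputs. For $X\in K$ and $\theta\in[0,1]$ put
\[
\eta_\theta(X)=\Bigl(\sum_{a=1}^n\theta^aX_a,\ \sum_{a=1}^n\theta^{n+a}X_a\Bigr)\in W^2.
\]
Since the $X_a$ span $W$, for every nonzero functional $\Lambda$ on $W^2$
\begin{equation}
\label{eq:polynomial}
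\theta\longmapsto\Lambda(\eta_\theta(X))\quad\text{is a nonconstant polynomial of degree at most }2n.
\end{equation}
Given $\delta>0$ and distinct $\theta_1,\dots,\theta_L\in[0,1]$, a \emph{layer} consists of $L$ copies of a unit, the $l$th of which has input $B+\delta\eta_{\theta_l}(X)$. The output of the layer is the average of the $L$ outputs.

\begin{lemma}[Reliability of a layer]
\label{lemma:layer}
Fix a hat $h$ and $\delta,\epsilon,R>0$. Call a coloring of the layer \emph{possible} if it has a solution for some $X\in K$ and $B\in W^2$. Call it \emph{bad} if, for some $X\in K$ and $|B|\le R$, it has a solution whose output is farther than $\epsilon$ from
\[
\frac1L\sum_{l=1}^L\Psi_h\bigl(B+\delta\eta_{\theta_l}(X)\bigr).
\]
There are $C,\gamma>0$, independent of $L$ and the $\theta_l$, such that for large $L$ at most $L^Ck!^{4L}$ colorings are possible and at most $e^{-\gamma L}k!^{4L}$ are bad.
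\end{lemma}

A \emph{network} is a sequence of maps $Z_1,\dots,Z_m:K\to W$ of the form $Z_\nu=\Psi_{h_\nu}(B_\nu)$. Here $h_\nu$ is a hat, and both components of $B_\nu:K\to W^2$ are real linear combinations of $X_1,\dots,X_n$ and $Z_1,\dots,Z_{\nu-1}$. A \emph{network map} is a map from $K$ to a power of $W$ whose components are linear combinations of the $X_a$ and the $Z_\nu$ of some network. Network maps are equivariant and piecewise linear.

Let $\mathcal L_\nu$ be the set of functionals of the unit for $h_\nu$. A point of an open top cell is \emph{clean} if each function $\Lambda(B_\nu(X))$, $\Lambda\in\mathcal L_\nu$, is either nonzero at this point or zero on a neighborhood of it.

\begin{lemma}
\label{lemma:network}
If a simple test map $K\to W^d$ has $z$ orbits of zeros, then some network map $F:K\to W^d$ has exactly $z$ orbits of zeros, and all its zeros are clean.
\end{lemma}

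\begin{proof}[Proof of Theorem~\ref{theorem:linear} modulo lemmas]
Take $F$ and its network from Lemma~\ref{lemma:network}. By \eqref{eq:polynomial} there is $\theta^*\in(0,1)$ with $\Lambda(\eta_{\theta^*}(\zeta))\ne0$ for all zeros $\zeta$ of $F$ and all $\Lambda\in\bigcup_\nu\mathcal L_\nu$. Hence there are $\kappa>0$, an interval $I\subset(0,1)$ around $\theta^*$, and connected neighborhoods $U_\zeta$ of the zeros, each inside an open top cell, such that for all $\zeta$, $\nu$, and $\Lambda\in\mathcal L_\nu$:
\begin{equation}
\label{eq:signs}
\begin{gathered}
|\Lambda(\eta_\theta(X))|\ge\kappa\quad\text{on }I\times U_\zeta,\\
\text{either }\Lambda(B_\nu(X))=0\text{ on }U_\zeta,\text{ or }|\Lambda(B_\nu(X))|\ge\kappa\text{ on }U_\zeta.
\end{gathered}
\end{equation}

Take a small $\delta>0$, put $\delta_\nu=\delta^{m+1-\nu}$, and choose distinct $\theta_1,\dots,\theta_L\in I$. We form a system with the following equations:
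\begin{enumerate}
\item the equation $X_1+\dots+X_n=0$;
\item for $\nu=1,\dots,m$, the equations of a layer for $h_\nu$ with parameter $\delta_\nu$, whose output we denote by $\widetilde Z_\nu$ and whose input $\widetilde B_\nu$ is obtained from $B_\nu$ by replacing each $Z_\mu$ with $\widetilde Z_\mu$;
\item the $d$ equations obtained from $F=0$ by the same replacement.
\end{enumerate}
There are $d'+1$ equations and $k(d'+1)+1$ unknowns, where $d'=d+4mL$. Each layer involves only its own and earlier unknowns. So, by $(I)$, a combination of (1) and (2) with sufficiently fast decreasing weights has all coefficients positive. Thus the system defines an affine map to $\R^{d'}$, and it remains to count its feasible colorings.

By $(II)$, a solution with $X=0$ is zero. By (1), we may therefore scale any nonzero solution so that $X\in K$. By $(II)$ again, $|\widetilde B_\nu|\le R$ for some $R$ independent of $L$ and $\delta\le1$. Apply Lemma~\ref{lemma:layer} to all layers with this $R$ and with $\epsilon=\delta^{m+1}$. For fixed $\delta$ and $L\to\infty$, the number of feasible colorings in which some layer is bad is at most
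\[
r^n\,m\,e^{-\gamma L}L^{Cm}\,k!^{4mL}=o\bigl(k!^{4mL}\bigr).
\]

Consider a solution in which no layer is bad. Below, the constants in $O(\cdot)$ depend only on the network and $F$. Since the maps $\Psi_{h_\nu}$ are Lipschitz, induction on $\nu$ gives
\[
\widetilde B_\nu=B_\nu(X)+O(\delta\cdot\delta_\nu),\qquad \widetilde Z_\nu=Z_\nu(X)+O(\delta_\nu).
\]
By (3) we get $F(X)=O(\delta)$. So, if $\delta$ is small, $X\in U_\zeta$ for some zero $\zeta$. The input of the $l$th unit of the $\nu$th layer is
\[
B_\nu(X)+\delta_\nu\bigl(\eta_{\theta_l}(X)+O(\delta)\bigr).
\]
By \eqref{eq:signs}, for small $\delta$ this input is regular, and the sign of each $\Lambda\in\mathcal L_\nu$ on it depends only on $\zeta$. Hence $\zeta$ determines the colors of $X_1,\dots,X_n$, and by $(III)$ it leaves $k!^4$ choices for each unit. This gives at most $r!\,z\,k!^{4mL}$ colorings. Dividing the total by $r!$, we obtain at most $(z+o(1))\,k!^{\,d'-d}$ Tverberg partitions.
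\end{proof}

\section{The unit and the proof of Lemma~\ref{lemma:unit}}

Let $y_1<y_2<y_3$ be the parameters of the hat and put $y_0=y_1/2$. Define $k$ \emph{left} and $k$ \emph{right} vectors in $\R^2$ by
\[
\ell_1=(1,-y_0),\quad \ell_2=\dots=\ell_k=(1,-y_1),\qquad
\rho_1=(-1,y_2),\quad \rho_2=\dots=\rho_k=(-1,y_3).
\]
Vectors with different indices are treated as different. The unknowns of the unit are $P_a,Q_a,Y_a,Y'_a$ for $a\in[k]$, and the equations are
\begin{gather}
P_1+\dots+P_k=b,\qquad Q_1+\dots+Q_k=b',\label{eq:split}\\
(1,0)\otimes P_1+(0,1)\otimes Q_1+\sum_{a=1}^k\ell_a\otimes Y_a+\sum_{a=1}^k\rho_a\otimes Y'_a=0.\label{eq:pair}
\end{gather}
Let $\mathcal L$ consist of the functionals $b_i-b_{i'}$, $b'_j-b'_{j'}$, and $(b'_j-b'_{j'})-y_e(b_i-b_{i'})$, for $i\ne i'$, $j\ne j'$, and $0\le e\le3$.

\begin{proof}[Proof of parts $(I)$ and $(II)$]
For $y_1<y<y_2$, the functional $(v_1,v_2)\mapsto yv_1+v_2$ is positive on all columns of \eqref{eq:pair}. Applying it and adding both equations \eqref{eq:split} gives $(I)$.

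The $P_a$ miss some color, so their total mass in color $j$ is exactly $b_j$. The same holds for the $Q_a$ and $b'$. Write $P_1=su_i$ and $Q_1=tu_j$. Equation \eqref{eq:pair} says that the sum of the columns of one color, weighted by their masses, is a vector $\pi=(\pi_1,\pi_2)$ independent of the color. Some color has no left vector, so $\pi_1\le s$ and $\pi_2\ge0$. Some color has no right vector, so $\pi_1\ge0$ and $\pi_2\le t$. Applying the positive functional to $\pi$ now bounds all masses, which gives $(II)$.
\end{proof}

From now on the input is regular. Then the $P_a$ receive the $k$ colors of positive mass in $b$, in any of the $k!$ orders, and similarly for the $Q_a$. So $s=b_i>0$, $t=b'_j>0$, and $t/s\notin\{y_0,\dots,y_3\}$.

\begin{claim}
\label{claim:count}
Given $P_1$ and $Q_1$, exactly $k!^2$ colorings of the $Y_a,Y'_a$ solve \eqref{eq:pair}, each in one way.
\end{claim}

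\begin{proof}
The vector $\pi$ is nonzero and lies in the first quadrant. Therefore every color other than $i$ and $j$ needs both a left and a right vector. Conversely, any left and any right vector express such a $\pi$ uniquely, with positive coefficients.

If $i=j$, the other $k$ colors use up all the vectors, and $\pi=(s,t)$. This gives $k!^2$ colorings.

If $i\ne j$, at most one left vector $\ell=(1,-y)$ and at most one right vector $\rho=(-1,y')$ remain for the colors $i$ and $j$. Comparing these two colors, we see that $(s,-t)$ is a combination of the remaining vectors. It is parallel to neither of them, so both do remain, and
\[
(s,-t)=\alpha\ell+\beta\rho,\qquad \alpha=\frac{sy'-t}{y'-y}\ne0,\qquad\beta=\frac{sy-t}{y'-y}\ne0.
\]
The signs of $\alpha$ and $\beta$ determine the colors of $\ell$ and $\rho$. Writing $\alpha_\pm,\beta_\pm\ge0$ for the positive and negative parts,
\[
\pi=(s,0)+\alpha_-\ell+\beta_-\rho=(0,t)+\alpha_+\ell+\beta_+\rho.
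\]
For any choice of $\ell$ and $\rho$ this vector lies in the first quadrant, because one of its two expressions omits $\ell$ and one omits $\rho$. It is nonzero by the positive functional. So the other vectors may be distributed arbitrarily, one left and one right per color. This gives $k^2(k-1)!^2$ colorings.
\end{proof}

Let $\lambda_\rho$ be the linear functional with $\lambda_\rho(\ell_1)=1$ and $\lambda_\rho(\rho)=0$. Let $\bar\lambda$ be the average of $\lambda_\rho$ over the $k$ right vectors.

\begin{claim}
\label{claim:mean}
The average of $kY_1+\bar\lambda(1,0)P_1+\bar\lambda(0,1)Q_1$ over these $k!^2$ solutions is $0$ if $i=j$, and $g(s,t)(u_i+u_j)$ if $i\ne j$. Here $g$ is a nonzero multiple of $h$.
\end{claim}

\begin{proof}
If $i=j$, the color of $Y_1$ is uniform among the other $k$ colors, and its partner $\rho$ is independent of this color. So $k\,\E Y_1=-\bar\lambda(s,t)u_i$, as required.

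Let $i\ne j$. With probability $1/k$ we have $\ell=\ell_1$. Then $\alpha=\lambda_\rho(s,-t)$ and $Y_1=\alpha_-u_i+\alpha_+u_j$. Otherwise $Y_1$ has a uniformly random color outside $\{i,j\}$, and its mass is $\lambda_{\rho'}(\pi)$, where $\rho'\ne\rho$ is its partner. Write $\E_1$ and $\E_2$ for the averages in these two cases. The $u_c$ with $c\ne i,j$ sum to $-(u_i+u_j)$, so
\[
k\,\E Y_1=\E_1[\alpha_-u_i+\alpha_+u_j]-\E_2[\lambda_{\rho'}(\pi)]\,(u_i+u_j).
\]
Since $\E_1[\alpha_+]=\E_1[\alpha_-]+\bar\lambda(s,-t)$ and $\E_2[\lambda_{\rho'}(s,0)]=\bar\lambda(s,0)$, we obtain the stated formula with
\[
g(s,t)=\E_1[\alpha_-]-\E_2\bigl[\lambda_{\rho'}(\alpha_-\ell+\beta_-\rho)\bigr].
\]
In the second term $\ell=(1,-y_1)$. Hence $g$ is continuous, and linear between the rays $t=y_is$, $i=1,2,3$. For $t\le y_1s$ both terms vanish. For $t\ge y_3s$ both averages equal $-\bar\lambda(s,-t)$, so $g=0$ again.

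It remains to see that $g\ne0$. For $\rho=(-1,y')$ and $\rho'=(-1,y'')$ we have $\lambda_{\rho'}(\rho)=(y'-y'')/(y''-y_0)$. Each of the cases $(y',y'')=(y_3,y_2)$ and $(y',y'')=(y_2,y_3)$ has probability $1/k$. So for $y_1s<t<y_2s$,
\[
g(s,t)=-\frac{(t-y_1s)(y_3-y_2)}{k}\left(\frac1{(y_3-y_1)(y_2-y_0)}-\frac1{(y_2-y_1)(y_3-y_0)}\right).
\]
The two denominators differ by $(y_1-y_0)(y_3-y_2)\ne0$.
\end{proof}

\begin{proof}[Proof of part $(III)$]
The count follows from Claim~\ref{claim:count}. The formulas in its proof show that the colorings depend only on the signs of the functionals in $\mathcal L$, and that the solutions are linear in $B$. The colors $i$ and $j$ are independent and uniform among the $k$ colors of positive mass in $b$ and in $b'$, respectively, and $g$ vanishes on the axes. So the expression in Claim~\ref{claim:mean} has average $k^{-2}\Psi_g(B)$. A suitable multiple of it is the required output.
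\end{proof}

\section{Layers and the proof of Lemma~\ref{lemma:layer}}

\begin{proof}[Proof of Lemma~\ref{lemma:layer}]
Consider the $L|\mathcal L|$ hyperplanes $\Lambda(B+\delta\eta_{\theta_l}(X))=0$ in the space $W^n\times W^2$ of pairs $(X,B)$. They cut it into $O(L^{k(n+2)})$ relatively open faces. Fix a face $\Omega$ which meets $K\times W^2$.

By \eqref{eq:polynomial}, at most $2n|\mathcal L|$ of the units have a non-regular input on $\Omega$. These units have a bounded number of colorings in total. Each of the other units, which we call regular, has $k!^4$ colorings, the same throughout $\Omega$. Summing over $\Omega$ bounds the number of possible colorings.

Choose the colorings of the regular units independently and uniformly. On $\Omega$ the output of a regular unit is a random linear function of $(X,B)$. Its matrix entries are bounded independently of $L$ and $\theta_l$, and its mean is $\Psi_h(B+\delta\eta_{\theta_l}(X))$.

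Apply Hoeffding's inequality \cite{hoeffding} to each matrix entry of the sum of these linear functions. Outside an event of probability $e^{-\gamma'L}$, the sum is within $\epsilon L/2$ of its mean simultaneously for all $(X,B)\in\Omega$ with $X\in K$ and $|B|\le R$. By $(II)$, the remaining units contribute $O(1)$. So $\Omega$ accounts for $O(e^{-\gamma'L}k!^{4L})$ bad colorings. Summing over $\Omega$ proves the lemma.
\end{proof}

\section{Networks and the proof of Lemma~\ref{lemma:network}}

Linear combinations of hats give all homogeneous piecewise linear functions on the quadrant which vanish near both axes. So $\Psi_h$ takes network maps to network maps for all such $h$. If $Q=tu_j$, then $-Q$ has mass $t$ in every color except $j$. Therefore, for $h$ vanishing on the axes,
\begin{equation}
\label{eq:color}
\Psi_h(b,Q)+\Psi_h(b,-Q)=\sum_{i\ne i'}h(b_i,t)(u_i+u_{i'})=(r-2)\sum_i h(b_i,t)u_i.
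\end{equation}

\begin{claim}
\label{claim:dense}
Every continuous equivariant map $K\to W$ is a uniform limit of network maps.
\end{claim}

\begin{proof}
The uniform limits form a vector space $\mathcal F$. It is closed under $\Psi_{\min}$, because $\min(s,t)$ is a limit of combinations of hats. Suppose $P=su_i$ and $Q=tu_j$ belong to $\mathcal F$, where $s,t\ge0$ and $i,j$ depend on the point of $K$. By \eqref{eq:color}, $\min(s,t)u_i$ and $\min(s,t)u_j$ belong to $\mathcal F$. Subtracting $\Psi_{\min}(P,Q)$ from their sum shows that $\mathbf 1_{i=j}\min(s,t)u_i$ does too.

Fix $a$. Let $\mathcal V$ be the space of continuous invariant functions $g$ on $K$ such that $g=O(x_a)$ and $g\,u_{c(a)}\in\mathcal F$. It contains $x_a$. It is closed under taking minima, since adding a multiple of $x_a$ makes any two of its members nonnegative. For all $R>0$ and $e,e'\in[n]$ it contains
\[
\min(Rx_a,x_e)\qquad\text{and}\qquad\min\bigl(Rx_a,\ \mathbf 1_{c(e)=c(e')}\min(x_e,x_{e'})\bigr).
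\]
Take two points in different orbits, both with $x_a>0$, and let $R$ be large. If their vectors $(x_e)_e$ differ, they are not proportional, since both have sum $r$. If these vectors agree, then some function of the second kind vanishes at exactly one of the points. In either case $\mathcal V$ realizes every pair of values at the two points.

A sublattice of $C(K/\Sigma)$ approximates uniformly every continuous function which it can match at each pair of points \cite{stone}. Hence $\mathcal V$ approximates every continuous invariant function vanishing on $\{x_a=0\}$.

Finally, write an equivariant map as $f=\sum_jf_ju_j$ with $\sum_j f_j=0$. Every color has total mass $1$, so $f=\sum_a(x_af_{c(a)})u_{c(a)}$. Each coefficient is continuous, invariant, and zero on $\{x_a=0\}$.
\end{proof}

\begin{claim}
\label{claim:relative}
Let $U$ be a compact subset of the union of the open top cells. A continuous equivariant map $f:K\to W$ vanishing on $U$ is a uniform limit of network maps vanishing on $U$.
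\end{claim}

\begin{proof}
Since $f=\sum_ax_af/r$, we may assume that $|f|\le Rx_a$ for some $a$ and some $R\ge1$. Let $A$ be a network map within a small $\epsilon$ of $f$, and put $\eta=\epsilon/\min_Ux_a$. Choose a combination of hats $h$ such that
\[
0\le h(s,t)\le s,\qquad h(s,t)=0\ \text{ for }s\le\eta t,\qquad h(s,t)=s\ \text{ for }2\eta t\le s\le2Rt.
\]
By \eqref{eq:color}, $\sum_ih(A_i,x_a)u_i$ is a network map. It vanishes on $U$, where $A_i\le\epsilon\le\eta x_a$. If $h(A_i,x_a)\ne A_i$, then either $A_i<2\eta$, or $2Rx_a<A_i\le Rx_a+\epsilon$ and so $A_i<2\epsilon$. Hence this map is within $O(\epsilon)$ of $f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:network}]
We first note that any network map $F:K\to W^d$ can be put in general position. Triangulate $K$ so that all maps of the network are affine on the simplices and all points which are not clean lie in the codimension one skeleton. For $w_1,\dots,w_n\in\R^d$ put $F_w=F+\sum_aw_a\otimes X_a$. For each $X\in K$ the map $w\mapsto F_w(X)$ is an affine surjection onto $W^d$, and $\dim W^d=\dim K$. So for almost all $w$ the map $F_w$ has no zeros on that skeleton. Its zeros are then clean, and it is affine and invertible near each of them.

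Let $f$ be the given simple test map. Surround its zeros by small disjoint closed balls, lying in open top cells and permuted by $\Sigma$. By Claim~\ref{claim:dense} there is a network map $F_1$ in general position which is close to $f$. It has the same degree $\pm1$ as $f$ on the boundary of each ball, so each ball contains a zero of $F_1$ of this local degree. Choose these zeros equivariantly. Let $U$ be an invariant union of small closed balls around them, on each of which $F_1$ is affine and invertible.

By Hopf's degree theorem there is a test map $f_1$ which equals $f$ outside the large balls, equals $F_1$ on $U$, and has no zeros outside $U$. By Claim~\ref{claim:relative} there is a network map $F_2$ which vanishes on $U$ and is arbitrarily close to $f_1-F_1$. Then $F=F_1+F_2$ has exactly the chosen zeros and is affine and invertible near them. Passing to $F_w$ with a small generic $w$ makes the zeros clean and keeps their number.
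\end{proof}

\section{Degree classes and the proof of Lemma~\ref{lemma:simple}}

Let $J_n=[r]^{*n}$ be the space of tuples $(X_1,\dots,X_n)$ of total mass $1$, and let $M=\Z^r/\Z(1,\dots,1)$. Then $\widetilde H^{n-1}(J_n;\Z)=M^{\otimes n}$, and the cochain dual to the facet $c$ represents $u_c=u_{c(1)}\otimes\dots\otimes u_{c(n)}$. For $\tau\in M^{\otimes n}$ let $\|\tau\|$ be the least number of terms $\pm u_c$ with sum $\tau$.

On $M^{\otimes kD}$ we let $\Sigma$ act diagonally, twisted by $\sgn^D$. For a subgroup $H\subset\Sigma$ put $\Nm_H=\sum_{\sigma\in H}\sigma$, and call the elements of its image \emph{$H$-norms}. Call $\tau\in M^{\otimes kD}$ a \emph{degree class} if it is the pullback of a generator under an equivariant map $J_{kD}\to W^D\setminus\{0\}$. Degree classes are invariant, and taking joins of maps shows that they are closed under tensor products. The map $X\mapsto X_1+\dots+X_k$ has the degree class
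\[
\omega=\sum_{\sigma\in\Sigma_k}\sgn(\sigma)\,u_{\sigma(1)}\otimes\dots\otimes u_{\sigma(k)},
\]
where $\Sigma_k\subset\Sigma$ is the stabilizer of the color $r$.

\begin{claim}
\label{claim:from}
If a test map $K_d\to W^d$ has $w$ Tverberg partitions, then some degree class in $M^{\otimes k(d+1)}$ is an integer combination of at most $k!\,w$ elements $u_c$.
\end{claim}

\begin{proof}
After a small equivariant perturbation, which creates no new partitions, all zeros of the test map lie in open top cells. Rescale $K_d$ to lie in $J_n$, where $n=k(d+1)+1$, and extend the map equivariantly to $f:J_n\to W^d$. The map $(\sum_aX_a,f):J_n\to W^{d+1}$ has the same zeros. Its restriction to $J_{n-1}$ has no zeros and defines a degree class. This class is represented by the obstruction cocycle of the extension to the cone $J_{n-1}*\{1\}$, and at most $r!\,w/r$ facets of this cone contain a zero.
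\end{proof}

\begin{claim}
\label{claim:to}
If $\tau'\in M^{\otimes kD}$ differs from a degree class by a $\Sigma$-norm, then some simple test map $K_{D+1}\to W^{D+1}$ has at most $k!\,\|\tau'\|$ orbits of zeros.
\end{claim}

\begin{proof}
Let $\tau'=\tau+\Nm_\Sigma y$ with $\tau$ a degree class. Then $\tau'\otimes\omega=\tau\otimes\omega+\Nm_\Sigma(y\otimes\omega)$. Every facet $c$ occurring in $y\otimes\omega$ uses at least $k$ colors, so its stabilizer is trivial. Changing an equivariant map inside the orbit of such a facet changes its class by any prescribed multiple of $\Nm_\Sigma u_c$. Hence $\tau'\otimes\omega$ is the class of an equivariant map $g:J_n\to W^{D+1}\setminus\{0\}$, where $n=k(D+1)$.

A point of $K_{D+1}$ has $n+r$ coordinates. Extend $g$ homogeneously and apply it to the first $n$ of them. This test map vanishes only where these $n$ coordinates vanish. The set where their total mass is at most $1/2$ is a disjoint union of $r!$ cones over $J_n$, freely permuted by $\Sigma$, since there the last $r$ coordinates must have distinct colors.

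On one of these cones, consider the extensions of the boundary map. By ordinary obstruction theory, every cocycle representing $\tau'\otimes\omega$ is the obstruction cocycle of some extension to the codimension one skeleton. So there is an extension to the cone with $\|\tau'\otimes\omega\|\le k!\,\|\tau'\|$ zeros of local degree $\pm1$, all in open top cells. Copy it equivariantly to the other cones.
\end{proof}

Claim~\ref{claim:from} bounds the number of terms, whereas Claim~\ref{claim:to} needs a bound on the coefficients as well. Tensor powers close this gap.

\begin{claim}
\label{claim:power}
Let $H\subset\Sigma$ have order $q$. Let $\tau=\sum_{c\in S}f(c)u_c\in M^{\otimes kD}$ be $H$-invariant modulo $q$. Then for every $t\ge1$ there is $\tau_t\equiv\tau^{\otimes t}\pmod q$ such that $\frac1q\Nm_H\tau_t$ is integral and
\[
\Bigl\|\tfrac1q\Nm_H\tau_t\Bigr\|\le Ct\,|S|^t,
\]
where $C$ does not depend on $t$.
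\end{claim}

\begin{proof}
Let $\langle a\rangle\in\{0,\dots,q-1\}$ be the residue of $a$, and put
\[
\tau_t=\sum_{c_1,\dots,c_t\in S}\langle f(c_1)\cdots f(c_t)\rangle\,u_{c_1}\otimes\dots\otimes u_{c_t}.
\]
For $\sigma\in H$ let $\sigma_i$ be its action on the $i$th factor alone. It preserves $\|\cdot\|$, and
\[
\sigma\tau_t-\tau_t=\sum_{i=1}^t\sigma_1\cdots\sigma_{i-1}(\sigma_i-1)\tau_t.
\]
If we fix all $c_j$ with $j\ne i$, the $i$th factor of $\tau_t$ is one of the $q$ elements $\sum_c\langle af(c)\rangle u_c$. Each of them is congruent to $a\tau$, so $\sigma-1$ takes it into $qM^{\otimes kD}$. Hence $(\sigma_i-1)\tau_t/q$ is integral and has norm $O(|S|^{t-1})$. It remains to write
\[
\tfrac1q\Nm_H\tau_t=\tau_t+\sum_{\sigma\in H}\frac{\sigma\tau_t-\tau_t}q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:simple}]
By Claim~\ref{claim:from} there is a degree class $\tau=\sum_{c\in S}f(c)u_c\in M^{\otimes kD}$ with $|S|<k!^D$. Apply Claim~\ref{claim:power} with $H=\Sigma$, and write $\tau_t=\tau^{\otimes t}+r!\,y$. Then
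\[
\tau'=\tfrac1{r!}\Nm_\Sigma\tau_t=\tau^{\otimes t}+\Nm_\Sigma y,
\]
and $\|\tau'\|<k!^{Dt}$ for large $t$. Claim~\ref{claim:to} gives a simple test map on $K_{Dt+1}$ with fewer than $k!^{Dt+1}$ orbits of zeros.
\end{proof}

\section{Proof of Theorem~\ref{theorem:prime}}

Let $r$ be an odd prime. Identify the colors with $\F_r$, and let $H\subset\Sigma$ be the group of translations. A linear functional $M\to\F_r$ is a function on $\F_r$ with sum zero, that is, a polynomial of degree at most $r-2$. So $\mathcal P_n$ is the dual space of $M^{\otimes n}/r$.

Let $\det:M^{\otimes kD}\to\Z$ be the product of the determinants of the $D$ blocks, taken in the basis $u_1,\dots,u_k$. It is $H$-invariant, modulo $r$ it is a nonzero multiple of $V$, and $\det(\omega^{\otimes D})=k!^D$. This is the chessboard cycle familiar from \cite{bmz}. Thus the hypotheses of (d) say that an integer lift $\tau=\sum_cf(c)u_c$ is $H$-invariant modulo $r$ and has $\det\tau\not\equiv0\pmod r$.

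\begin{proof}[Proof of {\rm(d)$\Rightarrow$(c)}]
The group $H$ acts freely on $J_{kD}$, whose dimension is that of the unit sphere of $W^D$. So any two $H$-equivariant maps $J_{kD}\to W^D\setminus\{0\}$ are equivariantly homotopic on the codimension one skeleton, and their classes differ by an $H$-norm. The functional $\det$ vanishes modulo $r$ on $H$-norms. Hence every degree class $\tau$ has $\det\tau\equiv\pm k!^D\not\equiv0$. Applying (d) to the class from Claim~\ref{claim:from} gives $k!\,w\ge k!^{\,d+1}$.
\end{proof}

\begin{proof}[Proof of {\rm(a)$\Rightarrow$(d)}]
Suppose $\tau=\sum_{c\in S}f(c)u_c$ satisfies the hypotheses of (d) and $|S|<k!^D$. Apply Claim~\ref{claim:power} to $H$, and put $m=Dt$. The element $\tau''=\frac1r\Nm_H\tau_t\in M^{\otimes km}$ is $H$-invariant, and
\[
\det\tau''=\det\tau_t\equiv(\det\tau)^t\not\equiv0\pmod r.
\]
The exact sequence $0\to\Z\to\Z[H]\to M\to0$ and dimension shifting \cite[Chapter~VI]{brown} give
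\[
\widehat H^0(H;M^{\otimes km})\cong\widehat H^{km}(H;\Z)\cong\Z/r,
\]
because $km$ is even. This group consists of the $H$-invariants modulo the $H$-norms, and $\tau''$ is nonzero in it. So $\omega^{\otimes m}=\lambda\tau''+\Nm_Hy$ for some $y$ and some $0\le\lambda<r$. Summing over representatives $\sigma$ of the cosets $\Sigma/H$, we get
\[
k!\,\omega^{\otimes m}=\lambda\sum_\sigma\sigma\tau''+\Nm_\Sigma y.
\]
On the other hand, $r\,\omega^{\otimes m}=\Nm_\Sigma\bigl(u_1\otimes\dots\otimes u_k\otimes\omega^{\otimes(m-1)}\bigr)$, and $k!\equiv-1\pmod r$. Hence $\tau'=-\lambda\sum_\sigma\sigma\tau''$ differs from the degree class $\omega^{\otimes m}$ by a $\Sigma$-norm. For large $t$,
\[
\|\tau'\|\le r!\,Ct\,|S|^t<k!^m.
\]
By Claim~\ref{claim:to} and Theorem~\ref{theorem:linear}, statement (a) fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ak} S.~Avvakumov and R.~Karasev. The affine Tverberg theorem revisited. arXiv:2609.12483, 2026.

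\bibitem{aks} S.~Avvakumov, R.~Karasev, and A.~Skopenkov. Stronger counterexamples to the topological Tverberg conjecture. \emph{Combinatorica}, 43, 2023. arXiv:1908.08731.

\bibitem{barany-kalai} I.~B\'ar\'any and G.~Kalai. Helly-type problems. \emph{Bull. Amer. Math. Soc.}, 59:471--502, 2022.

\bibitem{bb} M.~Blagojevi\'c and P.~V.~M. Blagojevi\'c. The number of Tverberg partitions beyond prime powers. arXiv:2610.32086, 2026.

\bibitem{bmz} P.~V.~M. Blagojevi\'c, B.~Matschke, and G.~M. Ziegler. Optimal bounds for the colored Tverberg problem. \emph{J. Eur. Math. Soc.}, 17:739--754, 2015.

\bibitem{brown} K.~S. Brown. \emph{Cohomology of Groups}. Springer, 1982.

\bibitem{bln} B.~Bukh, P.-S. Loh, and G.~Nivasch. Classifying unavoidable Tverberg partitions. \emph{J. Comput. Geom.}, 8:174--205, 2017.

\bibitem{cybenko} G.~Cybenko. Approximation by superpositions of a sigmoidal function. \emph{Math. Control Signals Systems}, 2:303--314, 1989.

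\bibitem{frick} F.~Frick. Counterexamples to the topological Tverberg conjecture. \emph{Oberwolfach Rep.}, 12:318--321, 2015.

\bibitem{grunbaum} B.~Gr\"unbaum. \emph{Convex Polytopes}. Springer, second edition, 2003.

\bibitem{hell2007} S.~Hell. On the number of Tverberg partitions in the prime power case. \emph{European J. Combin.}, 28:347--355, 2007.

\bibitem{hell2008} S.~Hell. Tverberg's theorem with constraints. \emph{J. Combin. Theory Ser. A}, 115:1402--1416, 2008.

\bibitem{hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem{mw} I.~Mabillard and U.~Wagner. Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems. arXiv:1508.02349, 2015.

\bibitem{vonneumann} J.~von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. In \emph{Automata Studies}, pages 43--98. Princeton University Press, 1956.

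\bibitem{ozaydin} M.~\"Ozaydin. Equivariant maps for the symmetric group. Preprint, University of Wisconsin--Madison, 1987.

\bibitem{sarkaria} K.~S. Sarkaria. Tverberg's theorem via number fields. \emph{Israel J. Math.}, 79:317--320, 1992.

\bibitem{sierksma} G.~Sierksma. Convexity without linearity; the Dutch cheese problem. Mimeographed notes, 1979.

\bibitem{soberon} P.~Sober\'on. An elementary proof of Sierksma's conjecture for seven points in the plane. arXiv:2604.18485, 2026.

\bibitem{stone} M.~H. Stone. The generalized Weierstrass approximation theorem. \emph{Math. Mag.}, 21:167--184, 1948.

\bibitem{tverberg} H.~Tverberg. A generalization of Radon's theorem. \emph{J. London Math. Soc.}, 41:123--128, 1966.

\bibitem{vz} A.~Vu\'ci\'c and R.~T. \v Zivaljevi\'c. Note on a conjecture of Sierksma. \emph{Discrete Comput. Geom.}, 9:339--349, 1993.

\bibitem{white} M.~J. White. On Tverberg partitions. \emph{Israel J. Math.}, 219:549--553, 2017.

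\end{thebibliography}

\end{document}
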